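# Adiabatic Evolution of Many-Body Systems at Fixed Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an adiabatic theorem for closed, extended systems of lattice fermions at fixed positive temperature. Given a class of finite-range, translation-invariant Hamiltonians, we construct one static interaction, arbitrarily weak and decaying with an arbitrarily high power, with the following effect. Once it is added, a Gibbs state driven at rate $\eta$ along any smooth path in the class stays within $O(\eta^\alpha)$ of an instantaneous Gibbs state, for local observables in the thermodynamic limit. The temperature and the chemical potential of that state move so as to keep the entropy and the particle density constant. We need no spectral gap, no smallness of the driving and no relation between $\eta$ and the temperature. We assume that the thermodynamic adiabat meets no phase transition, and we verify this at high temperature. The proof shows that the unitary dynamics produces local equilibrium in polynomial time. It rests on a bound for the number of entropy-increasing transitions that a random Hamiltonian can induce.

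## 1 Introduction

**Slow driving of extended systems.** The adiabatic theorem [Ka] says that a slowly driven quantum system follows its ground state as long as a gap protects it. For local observables of gapped lattice systems, this holds uniformly in the volume [BDF, MT]. At positive temperature one considers
$$i\partial_t\rho(t)=[\mathcal H(\eta t),\rho(t)],\qquad 0\le t\le 1/\eta, \tag{1.1}$$
with a Gibbs state as initial datum. Thermodynamics predicts that, as $\eta\to0$, the state $\rho(t)$ looks locally like the Gibbs state of $\mathcal H(\eta t)$ with the initial entropy and particle density. No gap should be needed.

Greenblatt, Lange, Marcelli and Porta [GLMP] obtained the first theorem for (1.1) that is uniform in the volume. For weak driving they compare $\rho(t)$ with the instantaneous Gibbs state at the initial temperature, up to an error containing $1/(\beta\eta^{d+2})$. Henheik, Lemm and Wessel [HLW] developed response theory for weakly interacting spins under a similar restriction. In both works the temperature must vanish with $\eta$. The authors of [GLMP] raise the question of the limit $\eta\to0$ at fixed temperature, and suggest that the Gibbs state should be renormalized in time.

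Jakšić, Pillet and Tauber [JPT] derived structural constraints on such a limit from the conservation of entropy. The isothermal theorems of [ASF, JP] concern a small system coupled to a reservoir, and assume ergodicity.

Some ergodic input is unavoidable. For free fermions with a time-dependent dispersion relation, all the $\mathcal H(s)$ commute, so $\rho(t)$ does not move and the prediction fails. In the derivation of hydrodynamics this input is supplied by an external noise [OVY] or is assumed [NY]. Rigorous results on thermalization such as [SHRE, BWGE, PSBM] use random matrices acting on the whole system or random initial states, and concern finite systems with a static Hamiltonian.

**Our result.** We prove the thermodynamic prediction after adding to the Hamiltonian a static interaction $\mathcal W$. It is translation invariant, conserves the particle number, and is as small as we wish in a norm with an arbitrary polynomial weight. It does not depend on $\eta$, on the volume, on the temperature or on the path. Theorem 3.3 states that
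$$\left|\operatorname{Tr}O\rho(t)-\frac{\operatorname{Tr}O\,e^{-\beta(\eta t)(\mathcal H(\eta t)-\mu(\eta t)\mathcal N)}}{\operatorname{Tr}e^{-\beta(\eta t)(\mathcal H(\eta t)-\mu(\eta t)\mathcal N)}}\right|\le C(\eta^\alpha+L^{-\alpha}),$$
where $L$ is the side of the system and $(\beta(s),\mu(s))$ is the curve of constant entropy and density. The system is closed, it may be metallic or strongly interacting, and the driving may be of order one. The hypothesis is that the pressure is regular along the curve.

**Ideas of the proof.** We use Yau's relative entropy method [Ya]. It requires that large blocks be in equilibrium at most times, and we have to derive this from the unitary dynamics.

The interaction $\mathcal W$ contains a Gaussian matrix on every block of a sequence of sizes, as a local counterpart of Deutsch's perturbation [De]. This matrix connects atypical states of the block with exponentially more numerous states of about the same energy. The argument has three steps.

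1. For every initial state, the number of transitions induced by this matrix in polynomial time is at most of the order of the volume (Lemma 4.1).
2. A transition cannot be undone. It writes many copies of a random pattern on the lattice, and a weak random potential dephases them (Proposition 4.3). The potential couples to a positive operator, so no Hamiltonian can refocus it.
3. Some of the transitions conserve the energy, so an atypical block decays at a polynomial rate. By the first step, atypical blocks are rare (Proposition 4.4).

The second step is a form of spectral averaging [We]. The use of high moments to cover initial states that depend on the randomness is inspired by the treatment of quantum advice in [CGLQ], and Lemma 4.2 resembles the hybrid argument of [BBBV]. The idea that insensitivity to resonant perturbations characterizes equilibrium goes back to [HKT].

**Structure of the paper.** Section 2 defines the model and Section 3 states the results. Section 4 proves the main theorem. Appendix A verifies its hypothesis at high temperature.

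## 2 The model

### 2.1 Lattice fermions

For a finite set $X\subset\mathbb Z^d$, let $\mathcal F_X$ be the fermionic Fock space over $\ell^2(X;\mathbb C^M)$. Let $\mathcal A_X\cong\mathcal B(\mathcal F_X)$ be the algebra generated by the creation and annihilation operators in $X$, and $\mathcal A_X^{\mathcal N}$ its gauge-invariant part. Gauge-invariant operators commute with all operators of disjoint support. We write $A_x$ for the translate of $A$ by $x$. The same notation is used on the torus $\Lambda_L=(\mathbb Z/L\mathbb Z)^d$.

An *interaction* is a sequence $\Phi=(\Phi_r)_{r\ge1}$ of self-adjoint operators $\Phi_r\in\mathcal A^{\mathcal N}_{[0,r)^d}$. It has *range* $r_0$ if $\Phi_r=0$ for $r>r_0$. We set
$$\|\Phi\|_p=\sum_r r^p\|\Phi_r\|,\qquad \mathcal H_L(\Phi)=\sum_{x\in\Lambda_L}\sum_{r\le L/2}\Phi_{r,x}.$$
For a cube $B$, we denote by $\Phi_B$ the sum of the terms $\Phi_{r,x}$ with $x+[0,r)^d\subset B$. The symbol $\mathcal N$ stands for the number operator and for the corresponding interaction. For a density matrix $\rho$ on $\Lambda_L$ we write $\rho(A)=\operatorname{Tr}\rho A$, $\rho(\Phi)=L^{-d}\rho(\mathcal H_L(\Phi))$ and $S(\rho)=-\operatorname{Tr}\rho\log\rho$.

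The pressure is $\mathsf P(\Phi)=\lim_L L^{-d}\log\operatorname{Tr}e^{-\mathcal H_L(\Phi)}$. Cutting into cubes gives the standard bounds
$$|\mathsf P(\Phi)-\mathsf P(\Phi')|\le\|\Phi-\Phi'\|_0,\qquad \big|\ell^{-d}\log\operatorname{Tr}e^{-\Phi_B}-\mathsf P(\Phi)\big|\le C\|\Phi\|_1/\ell, \tag{2.1}$$
for a cube $B$ of side $\ell$, and likewise for a torus.

### 2.2 Dynamics

Fix $r_0$ and $S_0$. Let $\mathcal E$ be the finite-dimensional space of interactions of range $r_0$, and let $\mathcal K=\{\Phi\in\mathcal E:\|\Phi\|_0\le S_0\}$.

Given a $C^2$ path $(\Phi_s)_{s\in[0,1]}$ in $\mathcal K$ and a static interaction $\mathcal W$, we put $\mathcal H(s)=\mathcal H_L(\Phi_s+\mathcal W)$. Given functions $\beta(s)$ and $\mu(s)$, we denote by $\langle\cdot\rangle_s$ the state with density matrix proportional to $e^{-\beta(s)(\mathcal H(s)-\mu(s)\mathcal N)}$. We let $\rho(t)$ be the solution of (1.1) that starts from $\langle\cdot\rangle_0$. It is translation invariant, and its entropy and particle number are constant.

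We use the Lieb–Robinson bound for fermions [NSY] in the following form. Let $\Phi$ have range $r$ and $\|\Phi\|_{2d}\le C$, and let $\tau_t$ be its Heisenberg dynamics. Then, for $A\in\mathcal A_X^{\mathcal N}$ and $A'\in\mathcal A_Y$,
$$\|[\tau_t(A),A']\|\le C|X|\,\|A\|\,\|A'\|\,e^{C|t|-\operatorname{dist}(X,Y)/r}. \tag{2.2}$$

## 3 Main result

Our hypothesis concerns only the equilibrium thermodynamics of a reference path $\Phi_s^\circ$, which will be either $\Phi_s+\mathcal W$ or $\Phi_s$. For $\mathbf q\in\mathbb R^2$ and $\Theta\in\mathcal E$, let
$$\mathsf p_s(\mathbf q,\Theta)=\mathsf P(q_1\Phi_s^\circ+q_2\mathcal N+\Theta).$$

**Assumption 3.1 (Regular adiabat).** There are $c_0>0$ and a Lipschitz curve $\mathbf q(s)=(\beta(s),-\beta(s)\mu(s))$, with $\beta(s)>0$, such that the following holds uniformly in $s$.

(a) The function $\mathsf p_s$ has a Lipschitz gradient for $|\mathbf q-\mathbf q(s)|<c_0$ and $\|\Theta\|_0<c_0$. We write
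$$\mathbf u_s(\mathbf q)=-\nabla_{\mathbf q}\mathsf p_s(\mathbf q,0),\qquad \omega_{s,\mathbf q}(\Theta)=-\partial_h\mathsf p_s(\mathbf q,h\Theta)\big|_{h=0}$$
for the energy and particle densities and for the equilibrium average of $\Theta$.

(b) These two functions have Lipschitz derivatives in $\mathbf q$, and $-\partial_{\mathbf q}\mathbf u_s\ge c_0$.

(c) Along the curve, the particle density and the entropy density $\mathsf p_s(\mathbf q,0)+\mathbf q\cdot\mathbf u_s(\mathbf q)$ are constant.

**Remark 3.2.** Conditions (a) and (b) express the absence of a phase transition, and (c) defines $\beta(s)$ and $\mu(s)$. For finite-range interactions the pressure is analytic at high temperature, and at every temperature if $d=1$ [Ar]. It is also analytic at any fixed temperature for weakly interacting fermions, gapless or not; see [GLMP, Appendix C].

**Theorem 3.3 (Main result).** Fix $d,M,r_0,S_0$ and $p$. There are $\alpha,\nu,\varepsilon_0>0$ such that, for every $0<\varepsilon\le\varepsilon_0$, there is an interaction $\mathcal W$ with $\|\mathcal W\|_p\le\varepsilon$ and the following property.

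Let $\Phi_s$ be any $C^2$ path in $\mathcal K$, let $\max(\eta,L^{-1})\le\varepsilon^\nu$, and let $O\in\mathcal A^{\mathcal N}_{[0,r_0)^d}$ with $\|O\|\le1$.

(i) If $\Phi_s^\circ=\Phi_s+\mathcal W$ satisfies Assumption 3.1, then
$$\sup_{0\le t\le1/\eta}\big|\operatorname{Tr}O\rho(t)-\langle O\rangle_{\eta t}\big|\le C(\eta^\alpha+L^{-\alpha}). \tag{3.1}$$

(ii) If $\Phi_s^\circ=\Phi_s$ satisfies Assumption 3.1, then the left side of (3.1) is at most $C\varepsilon^\alpha$.

The constant $C$ depends only on the fixed data, on the $C^2$ norm of the path, and on the curve and the constants in Assumption 3.1.

**Remark 3.4.**

(i) In part (i) the Hamiltonian is fixed and the error vanishes as $L\to\infty$ and $\eta\to0$, in any order. Part (ii) needs no information on the thermodynamics of $\mathcal W$. By Remark 3.2 it applies, for example, to weakly interacting metals at any positive temperature.

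(ii) The motion of $\beta$ and $\mu$ is visible already in linear response. Let $\Phi_s=\Phi+\lambda g(s)\mathcal P$ with $g(0)=0$, and suppose that the pressure is smooth. By (c), the averages of $\mathbf U=(\Phi^\circ_0,\mathcal N)$ do not change to first order in $\lambda$. Hence the first-order change of $\langle O\rangle_s$ is
$$-\beta\lambda g(s)\big[\langle\mathcal P;O\rangle-\langle\mathcal P;\mathbf U\rangle\langle\mathbf U;\mathbf U\rangle^{-1}\langle\mathbf U;O\rangle\big],$$
where the brackets are second derivatives of the pressure. The first term is the one found in [GLMP] at low temperature. The second comes from the renormalization of the Gibbs state.

(iii) The theorem has limits. The interaction $\mathcal W$ is obtained by a random construction and contains many-body terms, so nothing is claimed about a prescribed model such as the unperturbed Hubbard model. The exponent $\alpha$ is small and depends on $p$. We do not treat adiabats that cross a phase transition. For $\Phi_s+\mathcal W$, we verify Assumption 3.1 only at high temperature, as follows.

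**Corollary 3.5 (High temperature).** Let $p$ be large enough, depending on $d$. Suppose that for every $s$ the covariance matrix per site of $\Phi_s+\mathcal W$ and $\mathcal N$, in the tracial state, is nondegenerate. Then there is $q_0>0$ such that Assumption 3.1 holds for $\Phi_s+\mathcal W$, and hence (3.1) holds, for every initial datum with $\beta(0)>0$ and $|\mathbf q(0)|\le q_0$.

The nondegeneracy holds, for instance, for Hubbard-type Hamiltonians with nonvanishing hopping and small $\varepsilon$.

## 4 Proof of Theorem 3.3

We may assume $p\ge10d$. Constants may change from line to line.

### 4.1 Two estimates for Gaussian Hamiltonians

**Lemma 4.1 (Counting the transitions).** Let $H=H_0+\sum_j(g_jA_j+\bar g_jA_j^*)$ act on $\mathbb C^{\mathsf D}$, where the $g_j$ are finitely many independent standard complex Gaussians. Suppose that
$$\Big\|\sum_jA_j^*A_j\Big\|\le b^2,\qquad\Big\|\sum_jA_jA_j^*\Big\|\le\upsilon^2 .$$
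Let $k\ge\log\mathsf D$ be a positive integer, and let $10k\upsilon T(bT)^2\le1$. Put $Y_j=\int_0^Te^{itH}A_je^{-itH}dt$. Then
$$\mathbb P\Big(\Big\|\sum_jY_j^*Y_j\Big\|>25k\Big)\le e^{-k}.$$

*Proof.* Let $\partial_j=\partial/\partial g_j$. Say that a matrix-valued function $\Psi(g)$ belongs to $\mathcal R(a,\theta)$ if, for all $g$ and all $m\ge0$,
$$\Big\|\sum_{j_1,\dots,j_m}(\partial_{j_1}\cdots\partial_{j_m}\Psi)(\partial_{j_1}\cdots\partial_{j_m}\Psi)^*\Big\|^{1/2}\le a\theta^m .$$
The left side is the norm of a row of matrices, so it is submultiplicative. By the Leibniz rule, $\mathcal R(a,\theta)\cdot\mathcal R(a',\theta')\subset\mathcal R(aa',\theta+\theta')$. By Duhamel's formula, $e^{itH}\in\mathcal R(1,\upsilon|t|)$.

Let $U=e^{-iTH}$, so that $\partial_jU=-iUY_j$. Let $\mathcal V$ be the column with entries $A_j$, which has norm at most $b$. Then
$$\Gamma:=\sum_jY_j^*Y_j=\int_0^T\!\!\int_0^Te^{itH}\,\mathcal V^*(e^{-i(t-t')H}\otimes1)\mathcal V\,e^{-it'H}\,dt\,dt'$$
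belongs to $\mathcal R((bT)^2,3\upsilon T)$. Therefore both $\Psi=\Gamma^k$ and $\Psi=U\Gamma^k$ belong to $\mathcal R((bT)^{2k},4k\upsilon T)$.

View $\Psi$ as a vector in the Gaussian $L^2$ space with values in the Hilbert–Schmidt matrices. In both cases its squared norm is $z=\mathbb E\operatorname{Tr}\Gamma^{2k}$. On this space $[\partial_j,\partial_{j'}^*]=\delta_{jj'}$, and $\mathsf N=\sum_j\partial_j^*\partial_j$ is a number operator. Hence
$$\langle\Psi,\mathsf N(\mathsf N-1)\cdots(\mathsf N-k+1)\Psi\rangle=\sum_{j_1,\dots,j_k}\|\partial_{j_1}\cdots\partial_{j_k}\Psi\|^2\le\mathsf D\,(bT)^{4k}(4k\upsilon T)^{2k}\le1 .$$
Suppose that $z\ge1$. On the nonnegative integers, $x(x-1)\cdots(x-k+1)$ dominates the convex function $(x-k)_+^k$. Jensen's inequality thus gives
$$\sum_j\|\partial_j\Psi\|^2=\langle\Psi,\mathsf N\Psi\rangle\le(k+1)z .$$
Since $(\partial_jU)\Gamma^k=\partial_j(U\Gamma^k)-U\partial_j\Gamma^k$, we obtain
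$$\mathbb E\operatorname{Tr}\Gamma^{2k+1}=\sum_j\|(\partial_jU)\Gamma^k\|^2\le4(k+1)z\le8kz .$$
By Hölder's inequality, $z^{2k+1}\le\mathsf D\,(\mathbb E\operatorname{Tr}\Gamma^{2k+1})^{2k}$, so $z\le\mathsf D(8k)^{2k}$. This also holds if $z<1$. Markov's inequality gives $\mathbb P(\|\Gamma\|>8ek)\le\mathsf De^{-2k}\le e^{-k}$. ∎

**Lemma 4.2 (Averaging over many potentials).** Let $H=H_0+\sum_{\zeta\in\mathcal C}\lambda_\zeta K_\zeta$ act on $\mathbb C^{\mathsf D}$, with independent standard real Gaussians $\lambda_\zeta$ and self-adjoint $K_\zeta$ such that $\|\sum_\zeta K_\zeta^2\|\le b^2$. Let $\mathcal V_\zeta,\mathcal V'_\zeta:\mathbb C^{\mathsf D}\to\mathbb C^{\mathsf D}\otimes\mathbb C^{\mathsf D'}$ be fixed contractions, and put
$$\Sigma_\zeta=\mathcal V_\zeta^*(e^{-iuH}\otimes1)\mathcal V'_\zeta,\qquad \Sigma=|\mathcal C|^{-1}\sum_\zeta\Sigma_\zeta .$$
Let $\mathbb E_\zeta$ be the expectation over $\lambda_\zeta$ alone. If $\|\mathbb E_\zeta\Sigma_\zeta\|\le\tau$ for all $\zeta$ and all values of the other variables, then for $y>0$
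$$\mathbb P(\|\Sigma\|>2\tau+2y)\le4\mathsf D\exp\big(-y^2|\mathcal C|^{1/2}/(2b|u|)\big).$$

*Proof.* Let $X$ be one of $\pm\operatorname{Re}\Sigma$, $\pm\operatorname{Im}\Sigma$, and define $X_\zeta$ from $\Sigma_\zeta$ in the same way. Duhamel's formula gives $\|\sum_\zeta(\partial_\zeta X)^2\|\le b^2u^2$.

Put $\psi=e^{kX/2}$ with $k>0$. In an eigenbasis of $X$, with $\psi_i$ the eigenvalues of $\psi$,
$$|(\partial_\zeta\psi)_{ii'}|^2\le\tfrac{k^2}{8}\,|(\partial_\zeta X)_{ii'}|^2(\psi_i^2+\psi_{i'}^2).$$
Use the norm $\|\psi\|_2^2=\mathbb E\operatorname{Tr}\psi^*\psi$, and let $z(k)=\|\psi\|_2^2$. The Gaussian Poincaré inequality gives
$$\sum_\zeta\|\psi-\mathbb E_\zeta\psi\|_2^2\le\sum_\zeta\|\partial_\zeta\psi\|_2^2\le\tfrac14k^2b^2u^2z(k).$$
Now $z'(k)=|\mathcal C|^{-1}\sum_\zeta\langle\psi,X_\zeta\psi\rangle$. In the term $\zeta$, replace $\psi$ by $\mathbb E_\zeta\psi$. This costs at most $2\|\psi\|_2\|\psi-\mathbb E_\zeta\psi\|_2$, and what remains is at most $\tau z(k)$. Thus
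$$z'(k)\le\big(\tau+kb|u|\,|\mathcal C|^{-1/2}\big)z(k),\qquad z(0)=\mathsf D .$$
Integrate this inequality and apply Chernoff's bound to the largest eigenvalue of $X$. ∎

### 4.2 The perturbation at a given scale

Fix a large $\ell$ and an interaction $W^\flat$ of range $\ell$ with $\|W^\flat\|_p\le1$. It will be the sum of the perturbations built at smaller scales. All estimates below are uniform in $W^\flat$. Put
$$B=[0,\ell)^d,\quad V=\ell^d,\quad \delta=V^{-\gamma},\quad \kappa=V^{-4p-10d},\quad T=\kappa^{-3},$$
where $\gamma>0$ is chosen below. A quantity is *negligible* if it is $O(V^{-k})$ for every $k$. We omit integer parts.

Let $Q$ be a cube of side $\delta^{-20}$. Place in $B$ a number $R=(1-\delta^4)V/|Q|$ of disjoint translates of $Q$, and call the rest of $B$ the *reservoir*. Fix $\chi\in C_c^\infty((-1,1))$ with $\chi\ge0$ and $\sum_{k\in\mathbb Z}\chi(x-k)^2=1$.

**Templates.** A template describes a class of states of the block. It consists of:

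- an interaction $\Psi=W^\flat+\Phi'$, with $\Phi'$ in a $\delta^{20}$-net of $\mathcal K$;
- an interaction $\Xi=\theta W^\flat+\Theta$ and a number $\xi$, with $(\theta,\Theta,\xi)$ in a $\delta^{20}$-net of the ball of radius $1/\delta$ in $\mathbb R\times\mathcal E\times\mathbb R$;
- a point $\mathbf u'=(e,\varrho)\in\delta^5\mathbb Z^2$, with $|e|\le S_0+2$ and $\delta^{1/2}\le\varrho\le M-\delta^{1/2}$.

Let $J$ be the number of templates. We fix $\gamma$ so small that, for large $\ell$,
$$J\le V^{1/100},\qquad |Q|\le V^{1/100},\qquad \delta^{20}\ge\max(V^{-1/200},\ell^{-1}).$$
With a template we associate the contractions
$$f=\chi\big(\delta^{-5}(\Psi_B/V-e)\big)\,\chi\big(\delta^{-5}(\mathcal N_B/V-\varrho)\big),\qquad F=\mathbf 1(\Xi_B\le\xi V)\,f .$$

Let $D_\pm$ be the number of joint eigenvectors of $\Psi_Q/|Q|$ and $\mathcal N_Q/|Q|$ whose eigenvalues are within $\delta^5$ of $e\pm\delta^3$ and of $\varrho$, respectively. Let $D=\min(D_+,D_-)$, and choose orthonormal eigenvectors $v_1^\pm,\dots,v_D^\pm$ of these two kinds. The template is *admissible* if $D\ge1$ and
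$$D^R\ge e^{\delta^3V}\operatorname{rank}\mathbf 1(\Xi_B\le\xi V), \tag{4.1}$$
the rank being taken on $\mathcal F_B$.

**Markers.** Let $P$ be a cube of side $(\log V)^2$ with a corner at the origin. Let $\mathcal C$ be the set of occupation patterns in $P$, so that $1/|\mathcal C|$ is negligible. Let $\Pi_{\zeta,y}$ be the projection onto the pattern $\zeta$ in $P+y$.

Put $m=V^{3/4}$. A *placement* is a sequence $\mathbf y=(y_1,\dots,y_m)$ with
$$y_l\in\{3\ell(lV^2+k)e_1:\ 0\le k<V^2\}.$$
The cubes $P+y_l$ are at distance more than $\ell$ from each other and from $B$. The set $X_{\mathbf y}=B\cup\bigcup_l(P+y_l)$ lies in $[0,V^4)^d$. A *marker* consists of one pattern $\zeta$ written in all the cubes $P+y_l$.

**Transitions.** An index $j$ consists of:

- an admissible template, a placement $\mathbf y$ and a pattern $\zeta$;
- a sequence $\iota\in\{1,\dots,D\}^R$ and an integer $0\le i\le R$;
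- an occupation basis vector $\sigma\in\mathcal F_{X_{\mathbf y}}$ with $F^*\sigma\ne0$.

The *target* $\phi_j\in\mathcal F_{X_{\mathbf y}}$ is the following product vector. The $k$-th translate of $Q$ carries $v^+_{\iota_k}$ if $k\le i$, and $v^-_{\iota_k}$ if $k>i$. Each cube $P+y_l$ carries $\zeta$. The modes of the reservoir are filled in a fixed order until $\phi_j$ has as many particles as $\sigma$. This is possible because the reservoir has at least $\delta^4V$ sites and must receive $\varrho$ particles per site, up to a total error $O(\delta^5V)$.

Define the gauge-invariant operators
$$W_j=\sqrt{w_j}\;|\phi_j\rangle\langle\sigma|\,F,\qquad w_j^{-1}=J\,V^{2m}\,|\mathcal C|\,D^R\,(R+1).$$
The weights perform a uniform average over all components of $j$ except $\sigma$. Summing first over $\sigma$, or first over $\iota$, we find
$$\sum_jW_j^*W_j\le1,\qquad \Big\|\sum_jW_jW_j^*\Big\|\le2^{Mm|P|}e^{-\delta^3V}\le e^{-\delta^3V/2}. \tag{4.2}$$
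For the second bound we used (4.1) and the orthogonality of the targets for different $\iota$.

**The random interaction.** Let $g_j$ and $\lambda_\zeta$ be independent standard Gaussians, complex and real respectively. For a set $\mathcal J$ of indices put $G(\mathcal J)=\sum_{j\in\mathcal J}(g_jW_j+\bar g_jW_j^*)$, and let $G$ be the sum over all indices. The interaction $W$ has two terms,
$$\kappa\,G\qquad\text{and}\qquad V^{-1/100}\sum_\zeta\lambda_\zeta\Pi_{\zeta,0},$$
assigned to the cubes $[0,V^4)^d$ and $P$.

Given $\mathbf y$ and $z\in\mathbb Z^d$, count the cubes $P+y_l$ met by $X_{\mathbf y(j)}+z$. Let $\mathcal J_1(\mathbf y,z)$ be the set of $j$ for which this number is between $1$ and $V^{1/4}$, and $\mathcal J_2(\mathbf y,z)$ the set for which it is larger.

The block $B+z$ meets at most one of these cubes. For a uniformly random placement, each of its $m$ cubes meets at most one of them, and does so with probability at most $m/V^2$, independently of the others. So the placements contributing to $\mathcal J_2$ form a fraction at most $(m^2/V^2)^{V^{1/4}-1}$, which is negligible.

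The matrix Gaussian inequality [Tr, Theorem 4.1] states that
$$\mathbb P(\|G(\mathcal J)\|\ge t)\le2\mathsf De^{-t^2/2v},\qquad v=\Big\|\sum_{j\in\mathcal J}(W_j^*W_j+W_jW_j^*)\Big\| .$$
Here $\log\mathsf D\le MV^{4d}$, and there are at most $e^{V}$ pairs $(\mathbf y,z)$ for which the sets are nonempty. Hence, with probability tending to one, for all $\mathbf y$ and $z$,
$$\|G\|\le V^{3d},\qquad\|G(\mathcal J_1)\|\le V^{3d},\qquad\|G(\mathcal J_2)\|\text{ is negligible}. \tag{4.3}$$
With probability tending to one we also have $\max_\zeta|\lambda_\zeta|\le|P|$. On these events $\|W\|_p\le V^{-1/200}$.

### 4.3 Transitions are not undone

In this subsection and the next we work on an auxiliary torus $\Lambda$ of side $T^5$. We put $n=|\Lambda|$ and $t_1=V^{-1/2}$. For $\Phi\in\mathcal K$, we let $H$ be the Hamiltonian of $\Phi+W^\flat+W$ on $\Lambda$.

**Proposition 4.3.** With probability tending to one as $\ell\to\infty$,
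$$\Big\|\sum_jW_{j,x}^*\,e^{-iuH}\,W_{j,x'}\Big\|\le(nT)^{-2} \tag{4.4}$$
for all $\Phi\in\mathcal K$, $x,x'\in\Lambda$ and $|u|\le T$ such that $x\ne x'$ or $|u|\ge t_1$.

*Proof.* Fix $g$ satisfying (4.3). We first fix $\Phi,x,x',u$ as well.

*Step 1: a marker is erased slowly.* Given $\zeta,\mathbf y,z$, let $K=\sum_l\Pi_{\zeta,z+y_l}$ count the copies of the pattern. Write $H=H_0+H_1+H_2$ as follows.

- $H_2$ collects the transitions that meet more than $V^{1/4}$ of the cubes $P+z+y_l$.
- $H_1$ collects the other transitions that meet these cubes, and the terms of $\Phi+W^\flat$ that meet them.
- $H_0$ is the rest. It includes the random potential, and it commutes with $K$.

By (4.3), $\|H_2\|$ is negligible, so we may drop $H_2$ from $e^{-iuH}$. The operator $H_1$ changes $K$ by at most $V^{1/4}$, and
$$t_1\|H_1\|\le Ct_1m|P|\le V^{0.26}.$$
Consider the Dyson series in $H_1$ over a time at most $t_1$. To change $K$ by $m/2$ takes at least $V^{1/2}/2$ factors $H_1$. The terms of that order and higher sum to at most $e^{-V^{1/2}}$. In particular,
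$$\|\mathbf 1(K=m)\,e^{-iuH}\,\mathbf 1(K\le m/2)\|\ \text{ is negligible for }|u|\le t_1. \tag{4.5}$$

*Step 2: long times.* Let $u\ge t_1$; negative times are symmetric. The variable $\lambda_\zeta$ multiplies the operator
$$K_\zeta=V^{-1/100}\sum_{y\in\Lambda}\Pi_{\zeta,y}\ \ge\ V^{-1/100}K ,$$
which commutes with $K$. Shift the Gaussian integral over $\lambda_\zeta$ to the line $\mathbb R-ih$, with $h=V^{1/10}$. This gives
$$\big\|\mathbb E_\zeta e^{-iu(H_0+H_1)}\mathbf 1(K=m)\big\|\le e^{h^2/2}\sup_{\lambda_\zeta\in\mathbb R}\big\|e^{-u(iH_0+iH_1+hK_\zeta)}\mathbf 1(K=m)\big\| .$$
On the right is a contraction semigroup, so we may replace $u$ by $t_1$.

Expand again in $H_1$. In the terms of order less than $V^{1/2}/2$, we have $K\ge m/2$ throughout. Each of them therefore carries a factor $\exp(-hV^{-1/100}mt_1/2)=\exp(-V^{0.34}/2)$. The right side is thus at most
$$e^{V^{0.2}}\big(e^{V^{0.26}-V^{0.34}/2}+e^{-V^{1/2}}\big),$$
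which is negligible.

Take $z=x'$. The range of $W_{j,x'}$ lies in $\{K=m\}$, for the pattern and the placement of $j$. Apply Lemma 4.2 with $\mathcal V_\zeta$ equal to the column of the operators $|\mathcal C|^{1/2}W_{j,x}$ with pattern $\zeta$, and with $\mathcal V_\zeta'$ defined in the same way at $x'$. We have just shown that $\tau$ is negligible. Take $b=n$ and $y=|\mathcal C|^{-1/8}$. Since $\log\mathsf D\le Mn$, the left side of (4.4) is negligible, except with negligible probability.

*Step 3: short times.* Let $|u|\le t_1$ and $x\ne x'$. Let $K_j$ count the copies of the marker of $j$ placed at $x$. By (4.5) and the Cauchy–Schwarz inequality, it suffices to show that
$$\sum_jW_{j,x'}^*\,\mathbf 1(K_j>m/2)\,W_{j,x'} \tag{4.6}$$
has negligible norm.

Consider the number of $l$ with $x+y_l\in\{x'+y_1,\dots,x'+y_m\}$. Expose the $y_l$ one at a time, in increasing or decreasing order according to the sign of the first coordinate of $x-x'$. Each $l$ is then counted with conditional probability at most $m/V^2$. So this number exceeds $V^{1/4}$ only for a negligible fraction of the placements, and we discard these.

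For the remaining placements, call $y=x+y_l$ *free* if it is not among the $x'+y_{l'}$ and $P+y$ does not meet $B+x'$. At most $V^{1/4}+1$ positions are not free. Hence $\mathbf 1(K_j>m/2)\le\sum_{y\text{ free}}\Pi_{\zeta,y}$.

Fix a free $y$ and all components of $j$ except $\zeta$ and $\sigma$. The cube $P+y$ overlaps at most one cube of the marker at $x'$, and with a nonzero shift. On the overlap, $\Pi_{\zeta,y}$ tests whether $\zeta$ agrees with its own translate. On the rest of $P+y$ it acts as a projection $\Pi'_\zeta$, which commutes with $W_{j,x'}$.

A pattern that agrees with its translate on the overlap is determined by its values off the overlap. Therefore the projections $\Pi'_\zeta$ of such patterns are mutually orthogonal. Summing over $\sigma$ and averaging over $\zeta$ thus gives at most $1/|\mathcal C|$. So (4.6) is at most $m/|\mathcal C|$, up to the discarded fraction.

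*Step 4: all parameters.* On the event $\|W\|_p\le1$, the left side of (4.4) is Lipschitz in $(\Phi,u)$, with a constant polynomial in $V$. A union bound over $x,x'$ and over a net of polynomial size completes the proof. ∎

### 4.4 Atypical blocks are rare

**Proposition 4.4.** There is a constant $C_1$ such that, for large $\ell$, some realization of $W$ satisfies $\|W\|_p\le V^{-1/200}$ and has the following property.

Let $\Phi\in\mathcal K$, and take an admissible template with $\|\Phi'-\Phi\|_0\le\delta^{20}$. Put $X=F^*F-C_1\delta^2f^2$. Then every unit vector $\psi$ in a spectral subspace $\{|H-E|\le T^{-2}\}$ satisfies
$$\frac1n\sum_{x\in\Lambda}\langle\psi,X_x\psi\rangle\le\delta^{20}. \tag{4.7}$$

*Proof.* *Step 1: few transitions are resonant.* Apply Lemma 4.1, conditionally on the $\lambda_\zeta$, with
$$A_j=\kappa\sum_xW_{j,x},\qquad b=n,\qquad \upsilon=ne^{-\delta^3V/4},\qquad k=Mn .$$
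Its hypotheses hold by (4.2). Using a net of polynomial size in $\mathcal K$, we find a realization that satisfies $\|W\|_p\le V^{-1/200}$, (4.4), and
$$\sum_j\Big\|\sum_x\int_0^Te^{itH}W_{j,x}e^{-itH}\psi\,dt\Big\|^2\le Cn\kappa^{-2} \tag{4.8}$$
for all $\Phi\in\mathcal K$ and all unit vectors $\psi$.

Expand the square. By (4.4), the terms with $x\ne x'$ or $|t-t'|\ge t_1$ contribute at most $1$. In the others we replace $e^{-itH}\psi$ by $e^{-itE}\psi$, with a total error $O(n)$. Define
$$c(u)=\frac1n\sum_{x,j}\langle W_{j,x}\psi,e^{iu(H-E)}W_{j,x}\psi\rangle .$$
The left side of (4.8) is then $nT\int_{-t_1}^{t_1}c(u)\,du+O(n)$. Hence $|\int_{-t_1}^{t_1}c(u)\,du|\le C\kappa$. Moreover $|c|\le1$, and $|c(u)|\le(nT)^{-2}$ for $t_1\le|u|\le T$.

Put $\Delta=V^{1/8}$, and let $P_-,P_0,P_+$ be the spectral projections of $H-E$ on $(-\infty,-\Delta)$, $[-\Delta,\Delta]$ and $(\Delta,\infty)$. Bounding $P_0$ by a Gaussian function of $H-E$, we get
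$$\frac1n\sum_{x,j}\|P_0W_{j,x}\psi\|^2\le C\Delta\int e^{-\Delta^2u^2/2}c(u)\,du\le C\Delta(\kappa+\Delta^2t_1^3)\le CV^{-9/8}. \tag{4.9}$$

*Step 2: an atypical block has resonant transitions.* Fix $x$, which we drop from the notation, and fix the template, $\mathbf y$, $\zeta$ and $\iota$. Let $\phi_{i,\sigma}$ denote the targets, and put
$$\psi_i=\bigoplus_\sigma|\phi_{i,\sigma}\rangle\langle\sigma|F\psi,\qquad\text{so that}\quad\|\psi_i\|=\|F\psi\| .$$

Let $H'$ be the sum of the terms of $H$ that meet $X_{\mathbf y}$. Then $\|H'-\Psi_B\|\le C\delta^{20}V$, and $H-H'$ commutes with $|\phi_{i,\sigma}\rangle\langle\sigma|F$. By construction,
$$\|(\Psi_B-(e-\delta^3)V)\phi_{0,\sigma}\|\le C\delta^4V,\qquad\|(\Psi_B-(e+\delta^3)V)\phi_{R,\sigma}\|\le C\delta^4V,$$
and $\|F(\Psi_B-eV)\psi\|\le\delta^5V\|f\psi\|$. Commuting $H$ through, we obtain
$$\|(H-E+\delta^3V)\psi_0\|+\|(H-E-\delta^3V)\psi_R\|\le C\delta^4V\|f\psi\|+C\delta^{20}V .$$
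Since $\Delta\ll\delta^3V$, it follows that
$$\|P_+\psi_0\|^2+\|(1-P_+)\psi_R\|^2\le C\delta^2\|f\psi\|^2+C\delta^{34}. \tag{4.10}$$

The targets $\phi_{i-1,\sigma}$ and $\phi_{i,\sigma}$ differ only on one translate of $Q$ and on $O(|Q|)$ sites of the reservoir. They are therefore related by a gauge-invariant unitary $v$ supported on $O(|Q|)$ sites. Since $\|\Phi+W^\flat+W\|_{10d}\le C$, the tenfold commutator of $H$ with $v$ has norm at most $C|Q|^{10}$.

For any operator $A$ we have $\|P_+AP_-\|\le\|P_+[H,A]P_-\|/(2\Delta)$, because
$$P_+AP_-=\int_0^\infty e^{-t(H-E)}P_+[H,A]P_-e^{t(H-E)}\,dt .$$
Iterating this bound, $\|P_+vP_-\|\le C(|Q|/\Delta)^{10}\le CV^{-1.15}$. Consequently
$$\|P_+\psi_i\|^2\le\|P_+\psi_{i-1}\|^2+\|P_0\psi_{i-1}\|^2+CV^{-1.15}.$$
Summing over $i\le R\le V$ and using (4.10), we get
$$\|F\psi\|^2\le\sum_{i=0}^R\|P_0\psi_i\|^2+C_1\delta^2\|f\psi\|^2+C\delta^{34}+CV^{-0.15}.$$
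Average over $x,\mathbf y,\zeta,\iota$. By (4.9), the first term on the right becomes at most $CJ(R+1)V^{-9/8}\le CV^{-0.11}$. This proves (4.7). ∎

### 4.5 Local equilibrium

**Definition of $\mathcal W$.** Let $\ell_1$ be the smallest integer with $2V_1^{-1/200}\le\varepsilon$, and let $\ell_{k+1}=\ell_k^{\nu_1}$. Let $W^{(k)}$ be given by Proposition 4.4 at scale $\ell_k$, with $W^\flat=\sum_{k'<k}W^{(k')}$. Put $\mathcal W=\sum_kW^{(k)}$.

We fix the integer $\nu_1$ so large that $W^{(k)}$ has range $\ell_{k+1}$ and
$$\sum_{k'>k}\|W^{(k')}\|_p\le T_k^{-4d-4}.$$
For small $\varepsilon_0$ the construction applies at every scale, and $\|\mathcal W\|_p\le\varepsilon$.

Choose $\nu$ so that $\varepsilon^\nu\le T_1^{-4d-7}$. In case (i) of the theorem, let $k$ be the largest index with
$$\max(\eta,L^{-1})\le T_k^{-4d-7}. \tag{4.11}$$
In case (ii), let $k=1$. From now on all parameters refer to this scale.

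For some $\alpha>0$, the number $\delta^{1/2}$ is at most $\max(\eta,L^{-1})^\alpha$ in case (i), and at most $\varepsilon^\alpha$ in case (ii). So it suffices to bound the left side of (3.1) by $C\delta^{1/2}$. We may assume that $\delta$ is small.

Given $s$, let $\Psi=W^\flat+\Phi'$, where $\Phi'$ is a point of the net within $\delta^{20}$ of $\Phi_s$. In both cases, the interactions $\Psi$, $\Phi_s^\circ$ and $\Phi_s+\mathcal W$ are within $C\delta^{20}$ of each other in the norm $\|\cdot\|_0$. We write
$$\mathbf u_B=(\Psi_B,\mathcal N_B)/V,\qquad\mathbf u(s)=\mathbf u_s(\mathbf q(s)),\qquad\omega_s=\omega_{s,\mathbf q(s)} .$$

**Time averages.** Take a real even $\varphi\in C_c^\infty((-1,1))$ with $\int\varphi^2=1$, and put $\varphi_T(E)=T\varphi(T^2E)$. The function
$$\varpi(t)=\frac1{2\pi}\Big|\int\varphi_T(E)e^{itE}dE\Big|^2$$
is a probability density with negligible mass outside $[-T^3,T^3]$. For $\eta T^3\le s\le1-\eta T^3$, let $\bar\rho_s$ be the average of $\rho(s/\eta+t)$ over $|t|\le T^3$, with normalized weight $\varpi$.

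**Lemma 4.5.** Every admissible template with first component $\Psi$ satisfies
$$\bar\rho_s(F^*F)\le C_1\delta^2\bar\rho_s(f^2)+C\delta^{20}.$$

*Proof.* On the auxiliary torus, with $\Phi=\Phi_s$, let $\bar X=n^{-1}\sum_xX_x$. By (4.7) and Plancherel's identity,
$$\int\varpi(t)\,e^{itH}\bar Xe^{-itH}dt=\int\varphi_T(H-E)\,\bar X\,\varphi_T(H-E)\,dE\le\delta^{20}.$$
Restrict $\rho(s/\eta)$ to a cube of side $T^5$, regard it as a state on the auxiliary torus, and evaluate this inequality in it.

Let $\tau_t$ be the dynamics of $\Phi_s+W^\flat+W$ on $\Lambda_L$. This interaction has range $V^4$. By (2.2), if $|t|\le T^3$ and $x$ is farther than $T^4$ from the boundary of the cube, then $e^{itH}X_xe^{-itH}$ and $\tau_t(X_x)$ differ negligibly. The other $x$ form a fraction $O(1/T)$. By translation invariance,
$$\int_{|t|\le T^3}\varpi(t)\operatorname{Tr}\big(\rho(s/\eta)\,\tau_t(X)\big)\,dt\le2\delta^{20}.$$

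For $|t|\le T^3$, the true generator at time $s/\eta+t$ differs from that of $\tau_t$ by an interaction $\Phi''$ with $\|\Phi''\|_d\le C\eta T^3+T^{-4d-4}$. By (2.2) again, $\|[\mathcal H_L(\Phi''),\tau_{t'}(X)]\|\le CT^{4d}\|\Phi''\|_d$ for $|t'|\le T^3$. By Duhamel's formula and (4.11), we may replace $\tau_t$ by the true evolution with an error $O(1/T)$. ∎

**Lemma 4.6 (Local equilibrium).** For $\Theta\in\mathcal E$ with $\|\Theta\|_0\le1$,
$$|\bar\rho_s(\Theta)-\omega_s(\Theta)|\le C\Big(|\bar\rho_s(\mathbf u_B)-\mathbf u(s)|+\bar\rho_s\big(|\mathbf u_B-\mathbf u(s)|^2\big)+\delta\Big).$$

*Proof.* Let $f_{\mathbf u'}$ be the operator $f$ attached to $\mathbf u'\in\delta^5\mathbb Z^2$. We have $\sum_{\mathbf u'}f_{\mathbf u'}^2=1$, with $O(\delta^{-10})$ nonzero terms. Moreover
$$\Theta_B-\sum_{\mathbf u'}f_{\mathbf u'}\Theta_Bf_{\mathbf u'}=\tfrac12\sum_{\mathbf u'}[f_{\mathbf u'},[f_{\mathbf u'},\Theta_B]] .$$
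Since $\|[\Psi_B,\Theta_B]\|\le CV$, we have $\|[f_{\mathbf u'},\Theta_B]\|\le C\delta^{-5}$. Hence
$$\bar\rho_s(\Theta)=V^{-1}\sum_{\mathbf u'}\bar\rho_s(f_{\mathbf u'}\Theta_Bf_{\mathbf u'})+O(\delta). \tag{4.12}$$

By Assumption 3.1(b), the map $\mathbf u_s$ has an inverse $\mathbf q'(\mathbf u')$ with Lipschitz derivative on a ball of fixed radius around $\mathbf u(s)$. On this ball put
$$\mathsf S(\mathbf u')=\mathsf p_s(\mathbf q',0)+\mathbf q'\cdot\mathbf u',\qquad \hat\Theta(\mathbf u')=\omega_{s,\mathbf q'}(\Theta).$$
Call $\mathbf u'$ *near* if it lies in the concentric ball of half the radius. Near points satisfy the constraints in the definition of a template.

Fix a near $\mathbf u'$, and let $\mathbf u_\pm=\mathbf u'\pm(\delta^3,0)$. Consider the Gibbs state of $(\Psi_Q,\mathcal N_Q)$ with parameters $\mathbf q'(\mathbf u_\pm)$. By Chernoff's bound, (2.1) and Assumption 3.1(a), the window defining $D_\pm$ has probability at least
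$$1-4e^{-|Q|(c\delta^{10}-C\delta^{20})}\ge\tfrac12$$
in this state. Each eigenvector in the window has probability at most $e^{-|Q|(\mathsf S(\mathbf u_\pm)-C\delta^5)}$. Therefore
$$D^R\ge e^{V(\mathsf S(\mathbf u')-C\delta^3)}. \tag{4.13}$$

Let $\Xi=q_1'\Psi+q_2'\mathcal N-\delta\Theta$. By Assumption 3.1(a), there is a constant $C_2$ with $\mathsf P(\Xi)\le\mathsf p_s(\mathbf q',0)+\delta\hat\Theta(\mathbf u')+C_2\delta^2$. Put
$$\xi=\mathbf q'\cdot\mathbf u'-\delta\hat\Theta(\mathbf u')-(C_2+1)\delta^2 ,$$
and round $(\Xi,\xi)$ to the net, which costs $O(\delta^{20})$. Then
$$\operatorname{rank}\mathbf 1(\Xi_B\le\xi V)\le e^{\xi V}\operatorname{Tr}e^{-\Xi_B}\le e^{V(\mathsf S(\mathbf u')-\delta^2+C\delta^{20})}.$$
By (4.13), this template is admissible.

Since $\Xi_B/V\ge\xi-C\,\mathbf 1(\Xi_B\le\xi V)$, the definition of $\Xi$ gives
$$V^{-1}f_{\mathbf u'}\Theta_Bf_{\mathbf u'}\le\big(\hat\Theta(\mathbf u')+C\delta\big)f_{\mathbf u'}^2+C\delta^{-1}F^*F .$$
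By Lemma 4.5, the last terms contribute $O(\delta)$ in total to (4.12). By Assumption 3.1(b),
$$\hat\Theta(\mathbf u')\le\omega_s(\Theta)+\nabla\hat\Theta(\mathbf u(s))\cdot(\mathbf u'-\mathbf u(s))+C|\mathbf u'-\mathbf u(s)|^2 .$$
If $C$ is large, the right side exceeds $1\ge\|\Theta_B\|/V$ at all points that are not near. Summing over all $\mathbf u'$ in (4.12) gives the upper bound. The lower bound follows by replacing $\Theta$ with $-\Theta$. ∎

### 4.6 Conclusion: proof of Theorem 3.3

For a translation-invariant density matrix $\rho$ on $\Lambda_L$ that commutes with $\mathcal N$, define
$$h_s(\rho)=\mathbf q(s)\cdot\big(\rho(\Phi_s^\circ),\rho(\mathcal N)\big)+\mathsf p_s(\mathbf q(s),0)-L^{-d}S(\rho).$$
By (2.1) and the Gibbs variational principle, $h_s(\rho)\ge-C/L$.

**Lemma 4.7.** For $\Theta\in\mathcal E$ with $\|\Theta\|_0\le1$,
$$|\rho(\Theta)-\omega_s(\Theta)|^2+\rho\big(|\mathbf u_B-\mathbf u(s)|^2\big)\le C\big(h_s(\rho)+\delta^{10}\big).$$

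*Proof.* Perturb the Gibbs state by $\theta\Theta$, with $|\theta|<c_0$. The variational principle gives
$$-\theta\big(\rho(\Theta)-\omega_s(\Theta)\big)\le h_s(\rho)+C\theta^2+C/L .$$
Optimizing over $\theta$ bounds the first term.

For the second term, split the joint spectrum of $\mathbf u_B$ into cells of side $\delta^5$. On a cell with center $\mathbf u(s)+\mathbf v$,
$$|\mathbf u_B-\mathbf u(s)|^2=2\mathbf v\cdot(\mathbf u_B-\mathbf u(s))-|\mathbf v|^2+O(\delta^{10}).$$
For small $c>0$, the trace of $\exp\big(-V\mathbf q(s)\cdot\mathbf u_B+cV|\mathbf u_B-\mathbf u(s)|^2\big)$ over this cell is therefore at most
$$\exp V\big[\mathsf p_s(\mathbf q(s)-2c\mathbf v,0)-2c\,\mathbf v\cdot\mathbf u(s)-c|\mathbf v|^2+C\delta^{10}\big]\le\exp V\big[\mathsf p_s(\mathbf q(s),0)+C\delta^{10}\big].$$
Sum over the cells, and apply the variational principle to the restriction $\rho_B$ of $\rho$ to $B$. Finally, subadditivity of the entropy gives $S(\rho_B)/V\ge L^{-d}S(\rho)-C\ell/L$. ∎

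*Proof of Theorem 3.3.* The state $\langle\cdot\rangle_s$ has $|h_s|\le C\delta^{20}$. By Lemma 4.7, its energy, particle and entropy densities, and its average of $O$, are within $C\delta^5$ of their values on the adiabat. In particular, at all times the entropy and particle densities of $\rho(t)$ are within $C\delta^5$ of the constants in Assumption 3.1(c).

Let $\bar e(s)$ be the first component of $\mathbf u(s)$. For almost every $s$,
$$\tfrac{d}{ds}\mathsf p_s(\mathbf q(s),0)=-\dot{\mathbf q}(s)\cdot\mathbf u(s)-\beta(s)\,\omega_s(\dot\Phi_s).$$
Together with (c), this gives $\bar e'(s)=\omega_s(\dot\Phi_s)$. Write $\rho_s=\rho(s/\eta)$, and define the excess energy
$$\mathcal D(s)=\rho_s(\Phi_s+\mathcal W)-\bar e(s).$$
Then $|\mathcal D(0)|\le C\delta^5$, and by (1.1),
$$\mathcal D'(s)=\rho_s(\dot\Phi_s)-\omega_s(\dot\Phi_s). \tag{4.14}$$

The energy density changes by $O(\eta T^3)$ over the averaging time, and the entropy is concave. Therefore
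$$h_s(\rho_s),\quad h_s(\bar\rho_s),\quad|\bar\rho_s(\mathbf u_B)-\mathbf u(s)|\ \le\ C|\mathcal D(s)|+C\delta^5. \tag{4.15}$$
By Lemmas 4.6 and 4.7,
$$|\bar\rho_s(\dot\Phi_s)-\omega_s(\dot\Phi_s)|\le C|\mathcal D(s)|+C\delta .$$

Integrate (4.14). Since $\dot\Phi_s$ is Lipschitz, we may replace $\rho_s$ by $\bar\rho_s$ under the integral. The error, including the contribution of the endpoints, is $O(\eta T^3)$. Hence
$$|\mathcal D(s)|\le C\delta+C\int_0^s|\mathcal D(s')|\,ds',$$
and Gronwall's lemma gives $|\mathcal D(s)|\le C\delta$.

By (4.15), $h_s(\rho_s)\le C\delta$ for every $s\in[0,1]$. We may take $O$ self-adjoint. By translation invariance, $\operatorname{Tr}O\rho_s=\rho_s(\Theta)$ for the interaction $\Theta$ whose only term is $O$. Lemma 4.7 now gives $|\operatorname{Tr}O\rho_s-\langle O\rangle_s|\le C\delta^{1/2}$. ∎

## Appendix A. Check of Assumption 3.1 at high temperature

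Cluster expansions require weights that are exponential in the size of the support, and $\mathcal W$ does not have such decay. We use instead the detailed-balance generator of [CKG, DLL] and the Dobrushin-type argument of [RSA].

**Proposition A.1.** There are $p_0=p_0(d)$ and $b_0>0$ with the following property. Let $b=\|\Phi\|_{p_0}\le b_0$, and let $\omega$ be the state proportional to $e^{-H}$, where $H=\mathcal H_L(\Phi)$. Then, for even $A\in\mathcal A_X$ and $A'\in\mathcal A_Y$, uniformly in $L$,
$$|\omega(AA')-\omega(A)\omega(A')|\le C\|A\|\,\|A'\|\,|X|\,|Y|\,(1+\operatorname{dist}(X,Y))^{-2d-1}.$$

*Proof.* Let $c_i$ be the Majorana operators, normalized by $c_i^2=1$, and let $\mathsf a=[H,\cdot\,]$. Put
$$J_i=e^{-\mathsf a^2-\mathsf a/4}c_i,\qquad D_i=\tfrac{\sqrt{-1}}2\tanh(\mathsf a/4)(J_i^*J_i),$$
$$\mathcal L_iA=\sqrt{-1}\,[D_i,A]+J_i^*AJ_i-\tfrac12\{J_i^*J_i,A\},\qquad\mathcal L=\sum_i\mathcal L_i .$$
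We have $J_ie^{-H}J_i^*=e^{-H/2}J_i^*J_ie^{-H/2}$. Decomposing $J_i^*J_i$ into eigenvectors of $\mathsf a$, one finds $\omega\circ\mathcal L_i=0$.

The functions $(e^{-x^2-x/4}-1)/x$ and $\tanh(x/4)/x$ are Fourier transforms of integrable functions with exponential tails. So $J_i-c_i$ and $D_i$ are integrals, against such functions, of the time evolutions of $[H,c_i]$ and $[H,J_i^*J_i]$. We use the Lieb–Robinson bound for polynomially decaying interactions [NSY], whose prefactor grows like $e^{Cb|t|}$. For large $p_0$ and small $b_0$, it shows that $J_i-c_i$ and $D_i$ are sums over $r\ge1$ of operators supported within distance $r$ of $i$. These operators are odd and even respectively, and have norm at most $Cb\,r^{-3d-2}$.

We restrict to even operators. Let $\delta_iA=(A-c_iAc_i)/2$ and $d_i(A)=\|\delta_iA\|$. The $\delta_i$ are commuting projections of norm one, and $1-\delta_i$ removes the monomials containing $c_i$. By the above,
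$$\mathcal L_i=-2\delta_i+\sum_r\mathcal M_{i,r},\qquad\|\mathcal M_{i,r}\|\le Cb\,r^{-3d-2}.$$
Here $\mathcal M_{i,r}$ annihilates the even operators supported outside the ball of radius $r$ around $i$, and commutes with $\delta_j$ for $j$ outside that ball. In particular,
$$\|\mathcal M_{i,r}A\|\le Cb\,r^{-3d-2}\sum_{|l-i|\le r}d_l(A).$$

For $A_t=e^{t\mathcal L}A$ we have
$$\partial_t\delta_jA_t=(\mathcal L-\mathcal L_j-2)\delta_jA_t+\sum_r\delta_j\mathcal M_{j,r}A_t+\sum_{i\ne j}\sum_r[\delta_j,\mathcal M_{i,r}]A_t .$$
The semigroup generated by $\mathcal L-\mathcal L_j$ is contractive. With $k(x)=(1+|x|)^{-2d-1}$, Duhamel's formula gives
$$d_j(A_t)\le e^{-2t}d_j(A)+Cb\int_0^te^{-2(t-t')}\sum_lk(j-l)\,d_l(A_{t'})\,dt' .$$
Since $k*k\le Ck$, for small $b_0$ we obtain $d_j(A_t)\le Ce^{-t}\|A\|\sum_{x\in X}k(j-x)$. Thus $A_t\to\omega(A)$. Using $\omega\circ\mathcal L=0$, we get
$$\omega(AA')-\omega(A)\omega(A')=\int_0^\infty\sum_i\omega\big([J_i^*,A_t]\,[A'_t,J_i]\big)\,dt .$$
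Each commutator is bounded by $C\sum_jk(i-j)\,d_j(\cdot)$, and the claim follows. ∎

*Proof of Corollary 3.5.* For small $\mathbf q$ and $\Theta$, Proposition A.1 applies to $q_1(\Phi_s+\mathcal W)+q_2\mathcal N+\Theta$. For large $p$, it bounds the second and third cumulants of the extensive observables by $CL^d$. For the third cumulant, note that among three local terms one is separated from the other two by about half the diameter of the triple.

Second derivatives of the finite-volume pressure are Duhamel covariances, which are bounded by ordinary variances. This gives (a). Since $\mathcal H(s)$ and $\mathcal N$ commute with the Gibbs state at $\Theta=0$, the derivatives in $\mathbf q$ that appear in (b) are ordinary cumulants. This gives the regularity in (b). The matrix $-\partial_{\mathbf q}\mathbf u_s$ is positive definite at $\mathbf q=0$ by hypothesis, and hence also nearby.

For (c), fix the initial particle density. For each $s$, the equilibrium states with this density and small $\mathbf q$ are parametrized by $\beta$. Their entropy at $\beta=0$ does not depend on $s$. For $\beta>0$, its derivative in $\beta$ lies between $-C\beta$ and $-c\beta$. So, if $|\mathbf q(0)|$ is small, there is a unique small $\beta(s)>0$ with the initial entropy, and it is comparable to $\beta(0)$. The curve is Lipschitz because $\mathsf p_s$ and $\mathbf u_s$ are Lipschitz in $s$. ∎
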